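# Pointwise convergence of spherical means of integrable functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in $\mathbb R^d$, $d\ge4$, the spherical means with radii $r_k\downarrow0$ converge almost everywhere for every integrable function if and only if $\sum_k r_{k+N}/r_k<\infty$ for some $N$. This follows from a formula, sharp up to constants, for the weak type $(1,1)$ norm of the spherical maximal operator over an arbitrary set of radii.

## 1. Introduction

For $d\ge2$, $t>0$ and $f\in L^1_{\rm loc}(\mathbb R^d)$ put
$$\mathcal A_tf(x)=\int f(x+t\omega)\,d\theta(\omega),$$
where $\theta$ is the rotation invariant probability measure on the unit sphere. Given radii $r_1>r_2>\dots$ tending to zero, one asks whether
$$\lim_{k\to\infty}\mathcal A_{r_k}f(x)=f(x)\quad\text{a.e.}\tag{1.1}$$
For $r_k=2^{-k}$ this holds in $L^p$, $p>1$, by work of Calderón [1] and Coifman and Weiss [6]. Seeger, Tao and Wright [9] extended it to $L\log\log L$ and left the case of $L^1$ open. We solve the $L^1$ problem for all sequences when $d\ge4$.

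For a finite set $E=\{t_1<\dots<t_J\}$ let $\mathcal M_Ef=\max_{t\in E}|\mathcal A_tf|$. Let $\|\mathcal M_E\|$ be the best constant in the inequality $\alpha|\{\mathcal M_Ef>\alpha\}|\le C\|f\|_1$, and let
$$\Lambda(E)=\min_{N\ge1}\Big(N+\sum_{k\le J-N}\frac{t_k}{t_{k+N}}\Big).$$

**Theorem.** *If $d\ge4$, then $\|\mathcal M_E\|\approx\Lambda(E)$ for every finite $E\subset(0,\infty)$. The lower bound holds for all $d\ge2$.*

**Corollary.** *Let $d\ge4$.*

*(i) The convergence (1.1) holds for all $f\in L^1_{\rm loc}$ if and only if $\sum_kr_{k+N}/r_k<\infty$ for some $N$. The same condition characterizes the weak type $(1,1)$ of $\sup_k|\mathcal A_{r_k}f|$.*

*(ii) For every $f\in L^1_{\rm loc}$ one has $\mathcal A_{2^{-k}}f(x)=o(\log k)$ a.e. If $0<\phi(k)=o(\log k)$, then there is $f\in L^1_{\rm loc}$ with $\limsup_k|\mathcal A_{2^{-k}}f|/\phi(k)=\infty$ a.e.*

Thus the radii $1/k!$, and even $(k!)^{-\varepsilon}$, differentiate $L^1$, while no sequence with $\log(1/r_k)=o(k\log k)$ does. For $J\geq2$ consecutive dyadic radii the norm is comparable to $\log J$. We do not prove the upper bound for $d=2,3$, and we do not determine the best Orlicz class for the dyadic radii.

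We know of no earlier weak type $(1,1)$ inequality for an infinite set of radii. For dyadic radii the earlier results near $L^1$ include the $L\log L$ bound of Christ and Stein [4] and Christ's $H^1\to L^{1,\infty}$ bound [3]. The closest work is that of Cladek and Krause [5], who improved [9] to $L\log\log\log L(\log\log\log\log L)^{1+\varepsilon}$. Seeger and Wright [10] asked whether Fourier decay of a measure is enough for the weak type inequality. By [2] and [12] it is not.

The main new point is Proposition 1, which compares two radii with no loss depending on the height of $f$. Its use in §3 follows the division into an exceptional set, an $L^1$ part and an $L^2$ part found in [3] and [9]. Doubly exponential scales like ours appear in [5]. The lower bound uses a random form of the Venetian blind construction, as in Falconer's work on prescribed projections and Nikodym sets [7]. That such constructions can detect curvature goes back to Mattila [8].

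*Notation.* We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $d$, and $X\approx Y$ if also $Y\lesssim X$. Lebesgue measure is $|\cdot|$, expectation is $\mathbb E$, and $M_{HL}$ is the centered Hardy–Littlewood maximal operator.

## 2. Densities and pair energy

Let $f\ge0$ be bounded with compact support. Put $\mu=f\,dx$, $\|\mu\|=\|f\|_1$ and $\mathfrak m=\mu\times\theta$. The *density* of $f$ on the sphere of radius $t$ through $x$ with normal $\omega$ is
$$D_t(x,\omega)=t^{d-1}\mathcal A_tf(x+t\omega).$$

**Proposition 1.** *Let $d\ge4$. There is $\lambda_0=\lambda_0(d)>0$ such that, if $s\le t$ and $\operatorname{diam}\operatorname{supp}f\le\lambda_0s$, then for all $b,b'>0$*
$$\mathfrak m\{D_s\le b,\ D_t\ge b'\}\lesssim(b/b')^{1/2}\|\mu\|.$$

We reduce this to two inequalities, which are proved in §§4 and 5. By scaling let $s=1$.

Let $S_x$ be the unit sphere about $x$. We regard $\theta$ as a measure on $S_x$, and $\mathfrak m$ as a measure on pairs $(x,z)$ with $z=x+\omega\in S_x$. A *cell* is a member of a fixed dyadic decomposition of the sphere, translated to $S_x$. Put $F=\mathcal A_1f$ and $F_B=\mathcal A_1(f1_B)$, so that $\int_{x\in B}h(z)\,d\mathfrak m=\int hF_B$.

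Fix $a>0$ and define
$$G=\{M_{HL}F\le a\},\qquad\tau(z)=\operatorname{dist}(z,G),$$
$$\varphi(y,z)=|y-z|^2-1,\qquad P_\delta(B,z)=\int_B\frac{\delta\,d\mu(y)}{\delta^2+\varphi(y,z)^2}.$$
All points $z$ that matter lie within $1/10$ of some $S_x$ with $x\in\operatorname{supp}\mu$. For $h\le1$,
$$h^{-1}\mu\{y\in B:|\varphi(y,z)|\le h\}\lesssim h^{-d}\int_{B(z,2h)}F_B\lesssim h^{-1}\mu\{y\in B:|\varphi(y,z)|\le Ch\}.\tag{2.1}$$
Summing over dyadic $h\ge\delta$ gives
$$P_\delta(\mathbb R^d,z)\lesssim a\quad\text{if }\tau(z)\lesssim\delta\le1.\tag{2.2}$$
Since $\varphi(y,z)-\varphi(y,z')=\varphi(x,z)-\varphi(x,z')-2(y-x)\cdot(z-z')$, we also have
$$P_\delta(B,z)\approx P_\delta(B,z')\quad\text{if }B\subset B(x,r),\ \ |\varphi(x,z)-\varphi(x,z')|+r|z-z'|\lesssim\delta.\tag{2.3}$$

Let $\sigma_{xy}$ be the uniform measure on $\Sigma_{xy}=S_x\cap S_y$ of total mass $\theta*\theta(x-y)\approx|x-y|^{-1}$. Then
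$$\int_{S_x}hF_B\,d\theta=\int_B\int h\,d\sigma_{xy}\,d\mu(y).$$
The *pair energy* is the finite measure $d\Pi=d\sigma_{xy}(z)\,d\mu(x)\,d\mu(y)$. It is symmetric in $x$ and $y$.

Let $H_{x,r}=\{y:r/2<|y-x|\le r\}$ and $F_{x,r}=F_{H_{x,r}}$. Let $I\subset S_x$ be a cell of diameter $\alpha$, and let $z\in I$ and $y\in H_{x,r}$. Then $\sigma_{xy}(I)\lesssim\alpha^{d-2}/r$, and $\sigma_{xy}(I)=0$ unless $|\varphi(y,z)|\le2\alpha r$. Hence
$$\frac1{\theta(I)}\int_IF_{x,r}\,d\theta\lesssim\frac{\mu\{y\in H_{x,r}:|\varphi(y,z)|\le2\alpha r\}}{\alpha r}\lesssim P_{\alpha r}(H_{x,r},z).\tag{2.4}$$

In the other direction, let $\mathcal E$ be the averaging operator over a grid of cubes of *size* $\delta$, meaning side length in $(\delta/2,\delta]$. The set $\{z\in S_x:|\varphi(y,z)|\le C\delta\}$ is a band of width $O(\delta/|x-y|)$ around $\Sigma_{xy}$. So if $S\subset S_x$ and $\operatorname{dist}(x,B)\ge\delta$, then (2.1) gives, with a constant $C_0\ge1$,
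$$\int_S\mathcal EF_B\,d\theta\lesssim\int_B\sigma_{xy}\big\{z:\operatorname{dist}(z,S)\le C_0\delta/|x-y|\big\}\,d\mu(y).\tag{2.5}$$

Put $\lambda_i=\lambda_0^{2^{i/2}}$ for $i\in\mathbb Z$, so that $\lambda_{i+2}=\lambda_i^2$. A pair $x,y$ has *generation* $i\ge0$ if $\lambda_{i+1}<|x-y|\le\lambda_i$. Let $B_{xy}$ be the ball of radius $4|x-y|$ about $(x+y)/2$. A triple $(x,y,z)$ of generation $i$, with $z\in\Sigma_{xy}$, is *admissible* if
$$\tau(z)\le\lambda_{i-2}\quad\text{and}\quad P_{\lambda_{i+2}}(B_{xy},z)\le C_1a.$$
Note that $\lambda_{i+2}/\lambda_{i+1}\le\lambda_i^{1/12}\lambda_{i-2}$. By (2.2) and (2.3), if $C_1$ is large and $\lambda_0$ is small, the triple is admissible whenever
$$\text{some }z'\in S_x\text{ satisfies }\tau(z')\le\lambda_{i+2}\text{ and }|z-z'|\le C_0\lambda_{i+2}/|x-y|.\tag{2.6}$$

Let $K$ be the absolute constant chosen in §5; we take $\lambda_0$ small in terms of $K$ and $d$. Set
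$$V=\Pi\{\text{admissible triples}\},\qquad V_0=\Pi\{\tau(z)\le|x-y|^K\}.$$
We shall prove that
$$V\lesssim V_0+a\|\mu\|,\tag{2.7}$$
$$V_0\lesssim Ta\|\mu\|+T^{-1}V\quad\text{for all large }T.\tag{2.8}$$
Since $V$ is finite, these give $V\lesssim a\|\mu\|$.

*Proof of Proposition 1.* For fixed $x$, the measure $D_t(x,\cdot)\,d\theta$ is the $\mu$-integral over $y$ of uniform measures of mass $\approx|x-y|^{-1}$ on the spheres $\{\omega:\omega\cdot(y-x)=|x-y|^2/2t\}$. Sliding along meridians by at most $|x-y|$ carries this sphere to the one with $t=1$. If $x+\omega\in G$, the resulting triple is admissible by (2.6). Therefore
$$\int_{x+\omega\in G}D_t\,d\mathfrak m\lesssim V\lesssim a\|\mu\|.$$
Also $\mathfrak m\{D_1\le b,\ x+\omega\notin G\}\le b\,|\mathbb R^d\setminus G|\lesssim b\|\mu\|/a$. Now take $a=(bb')^{1/2}$. ∎

## 3. Reduction to Proposition 1

**Proposition 2.** *Let $d\ge4$, and let $E$ be a finite set whose consecutive elements have ratio at least $2$. Let $0<w_t,\epsilon_t\le1$ for $t\in E$. Let $\mathcal F$ be a set of pairs $s<t$ in $E$, and suppose that $\sum_{t\in E'}w_t\le H$ whenever $E'\subset E$ contains no pair from $\mathcal F$. Then $\max_tw_t|\mathcal A_tf|$ has weak type $(1,1)$ norm*
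$$\lesssim1+H+\sum_t\epsilon_t+\sum_{(s,t)\in\mathcal F}(s/t)^{3/2}(\epsilon_s\epsilon_t)^{-1/2}.$$

*Proof.* We may take $f\ge0$ bounded with compact support, and estimate the set where the maximal function exceeds a large constant. Off $\{M_{HL}f>1\}$ we have $f\le1$ a.e., so that part of $f$ is harmless.

Decompose $\{M_{HL}f>1\}$ into Whitney cubes $q$ with centers $c_q$ and side lengths $l_q$. Then $m_q=\int_qf\lesssim|q|$. After subdividing the cubes and splitting them into $O(1)$ families, we may assume that $|c_q-c_{q'}|\ge C_*(l_q+l_{q'})$ for $q\ne q'$, where $C_*\ge\sqrt d/\lambda_0$ is large.

Put $F_{q,t}=\mathcal A_t(f1_q)$. The terms with $t<C_*l_q$ are supported in a set of measure $O(\|f\|_1)$, so from now on $t\ge C_*l_q$. The sets $\{F_{q,t}>1/\epsilon_t\}$ have total measure at most $\sum_t\epsilon_t\|f\|_1$, and we discard them.

Next fix $q$, and let $\mathfrak m$ correspond to $f1_q$. Let $\mathcal C_t=\{(x,\omega):\epsilon_t<F_{q,t}(x+t\omega)\le1/\epsilon_t\}$. Removing one element from each pair in $\mathcal F$ shows that $\sum_tw_t1_{\mathcal C_t}\le H+\sum_{\mathcal F}1_{\mathcal C_s\cap\mathcal C_t}$. Proposition 1 with $b=s^{d-1}/\epsilon_s$ and $b'=t^{d-1}\epsilon_t$ now gives
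$$\sum_tw_t\int_{\epsilon_t<F_{q,t}\le1/\epsilon_t}F_{q,t}=\sum_tw_t\mathfrak m(\mathcal C_t)\lesssim\Big(H+\sum_{\mathcal F}(s/t)^{3/2}(\epsilon_s\epsilon_t)^{-1/2}\Big)m_q.$$
Chebyshev's inequality disposes of this part. It remains to prove, for each $t$, that
$$\Big|\Big\{\sum_q\min(F_{q,t},\epsilon_t)>C\Big\}\Big|\lesssim\sum_{q:\,C_*l_q\le t}(\epsilon_t+l_q/t)\,m_q.\tag{3.1}$$

**Truncation with cancellation.** By scaling let $t=1$, and write $\epsilon=\epsilon_t$. Use polar coordinates $z=c_q+u\omega$. For $x\in q$ the sphere $S_x$ is a graph $u=\rho_x(\omega)$ with $|\rho_x-1|+|\nabla\rho_x|\lesssim l_q$. Define
$$U(\omega,u)=\int_q1_{\{\rho_x(\omega)<u\}}f(x)\,dx,\qquad U_q(\omega,u)=\inf_{h\ge0}\big(U(\omega,u-h)+\kappa h\big),$$
where $\kappa=\epsilon+m_q/l_q$. This is the rising sun construction.

The function $U$ is Lipschitz, and its radial derivative satisfies $\dot U\approx F_{q,1}$. Moreover $U(\omega',u')\ge U(\omega,u)$ when $u'-u\ge Cl_q|\omega-\omega'|$. The Lipschitz function $U_q$ inherits this monotonicity. Hence, with $C'$ independent of $C_*$,
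$$|\nabla_\omega U_q|\le C'l_q\dot U_q,\qquad U_q=0\text{ for }u\le1-C'l_q,\qquad U_q=m_q\text{ for }u\ge1+C'l_q.\tag{3.2}$$
Almost everywhere $\dot U_q\le\kappa$, and either $\dot U_q=\dot U$ or $\dot U_q=\kappa$. So $\dot U_q\gtrsim\min(F_{q,1},\epsilon)$.

Let $\bar U_q$ be the function of $u$ alone that rises linearly from $0$ to $m_q$ on $|u-1|\le C'l_q$. It also satisfies (3.2). Its derivative is $\lesssim\mathcal A_11_{B(c_q,2C'l_q)}$. These balls are disjoint, so the sum over $q$ of the derivatives is $O(1)$.

Let $\chi$ belong to a smooth partition of unity on the sphere, subordinate to caps of radius $1/10$. Put $h_q=\chi(\omega)\,\partial_u(U_q-\bar U_q)$. For (3.1) it suffices to show that $\|\sum_qh_q\|_2^2\lesssim\sum_q(\epsilon+l_q)m_q$. The diagonal terms obey this bound. For $q\ne q'$ and $r=|c_q-c_{q'}|$, the supports are disjoint unless $r\le1/2$, and we claim that
$$|\langle h_q,h_{q'}\rangle|\lesssim m_qm_{q'}(l_q+l_{q'})r^{-2}.\tag{3.3}$$
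Summing (3.3) over $l_{q'}\le l_q$ gives $O(l_qm_q)$, as required.

To prove (3.3), put $\eta=(l_q+l_{q'})/r\le1/C_*$. Use the coordinates $u=|z-c_q|$, $u'=|z-c_{q'}|$ and the direction $\zeta$ of $z$ from the line through the centers. If $\varrho$ is the distance to that line, then
$$dz=r^{-1}uu'\varrho^{d-3}\,du\,du'\,d\zeta.$$
Fix $\zeta$. On the rectangle $|u-1|\le C'l_q$, $|u'-1|\le C'l_{q'}$ we have $\varrho\approx1$ and $|\partial_uz|+|\partial_{u'}z|\lesssim1/r$. Thus $uu'\varrho^{d-3}\chi(\omega)\chi(\omega')$ is constant there up to $O(\eta)$.

Let $X\in\{U_q,\bar U_q\}$ and $X'\in\{U_{q'},\bar U_{q'}\}$. By (3.2),
$$\frac{\partial(X,X')}{\partial(u,u')}=(1+O(\eta))\,\dot X\dot X'.$$
By Stokes' theorem and the boundary values in (3.2), this Jacobian has integral $m_qm_{q'}$ over the rectangle. So the four terms of $\langle h_q,h_{q'}\rangle$ cancel up to $O(\eta\,m_qm_{q'}/r)$. ∎

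**The upper bound in the Theorem.** Let $N$ attain $\Lambda=\Lambda(E)$. An interval $[t,2t]$ contains at most $2\Lambda$ points of $E$. So $N'=\lceil2\Lambda\rceil$ satisfies $N'\ge2N$ and $t_{k+N'}\ge2t_k$. Moreover
$$\sum_k(t_k/t_{k+N'})^{1/2}\le\frac12\sum_k\Big(\frac{t_k}{t_{k+N}}+\frac{t_{k+N}}{t_{k+2N}}\Big)\le\Lambda.$$

Split $E$ according to $k$ modulo $N'$. A class with one element has norm at most $1$. To any other class $s_1<s_2<\dots$ apply Proposition 2 with $w=H=1$, with $\mathcal F$ the set of all pairs, and with $\epsilon_j$ the larger of those ratios $s_{j-1}/s_j$, $s_j/s_{j+1}$ that are defined. For $j<j'$ we have $\epsilon_j\epsilon_{j'}\ge(s_j/s_{j'})^2$. So the class has norm $\lesssim1+\sum_j(s_j/s_{j+1})^{1/2}$. Adding the measures of the level sets gives $\|\mathcal M_E\|\lesssim\Lambda$.

**The Corollary.** The condition in (i) says exactly that $\Lambda$ is bounded on the initial segments of the sequence. By the Theorem this is equivalent to the weak type inequality, which gives (1.1) by density.

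For (ii), apply Proposition 2 to the radii $2^{-k}$, $k\ge3$, with $w=1/\log k$ and $\epsilon=k^{-2}$. Let $\mathcal F$ consist of the pairs of indices with $k'\ge k+10\log k$. All the terms in the bound are $O(1)$. Hence $\sup_k|\mathcal A_{2^{-k}}f|/\log k$ is of weak type $(1,1)$, and density gives the first assertion.

The test functions in §6 have arbitrarily small support. So for radii below $1/4$ the lower bound also holds on the torus $\mathbb T^d$. Stein's theorem [11] says that if $T_k$ are bounded translation invariant operators on $L^1(\mathbb T^d)$ whose maximal operator is not of weak type $(1,1)$, then $\limsup_k|T_kf|=\infty$ a.e. for some $f\in L^1(\mathbb T^d)$. This gives both negative assertions, since $\Lambda(\{2^{-k}:J\le k\le2J\})\approx\log J$.

## 4. Proof of (2.7)

Fix an integer $L$ with $\lambda_{i+L}\le\lambda_{i+1}^K$. Fix an integer $L'$ such that $\rho_i=\lambda_{i-L'}$ satisfies $\lambda_{i-2}\le\rho_i^{2K+3}$. Both depend only on $K$.

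Take two copies of the dyadic grid, translated by independent uniform vectors in $[0,1]^d$. Let $\mathcal E_i$ average over the cubes of size $\lambda_i$ in the first grid. Let $\mathcal Q_i$ be the family of cubes of size $\rho_i$ in the second grid, and let $Q_i(x)$ be the one containing $x$. For $Q\in\mathcal Q_i$ put
$$w_Q=\mathcal E_{i-2}F_Q,\qquad g_Q=\mathcal E_{i+2}F_Q,\qquad h_Q=\mathcal E_{i+L+2}F_Q.$$

Let $\chi_i$ be the indicator of the union of those first-grid cubes of size $\lambda_{i-2}$ that meet $\{\tau\le\lambda_{i-2}\}$. It decreases with $i$. On its support $\mathcal E_{i-2}F\le a_1/4$, where $a_1=Ca$.

Let $\Phi(u)=u^2$ for $u\le a_1$ and $\Phi(u)=2a_1u-a_1^2$ for $u\ge a_1$. Put $\Delta(u,w)=\Phi(u)-\Phi(w)-\Phi'(w)(u-w)\ge0$, and
$$W=\sum_{i\ge0}\sum_{Q\in\mathcal Q_i}\int\chi_i\,\Delta(h_Q,w_Q)=\sum_{i\ge0}\sum_{Q\in\mathcal Q_i}\int\chi_i\big(\Phi(h_Q)-\Phi(w_Q)\big).$$

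**A telescoping sum.** We first show that
$$\mathbb EW\lesssim V_0+a\|\mu\|.\tag{4.1}$$
Put $i'=i+L+4$. Then $h_Q$ is the sum of the $w_{Q'}$ over $Q'\in\mathcal Q_{i'}$ with $Q'\subset Q$. We have $\Phi(u)\le2a_1u$ and $\Phi(\sum u_j)\le\sum\Phi(u_j)+\sum_{j\ne k}u_ju_k$. So the $i$th term of $W$ is at most
$$Y_{i'}-Y_i+2a_1\int(\chi_i-\chi_{i'})F+\int\chi_{i'}(z)\,\mathcal E_{i'-2}F_{Q_i(x)\setminus Q_{i'}(x)}(z)\,d\mathfrak m,$$
where $Y_i=\sum_{Q\in\mathcal Q_i}\int\chi_i\Phi(w_Q)\le2a_1\|\mu\|$. The first three terms sum over $i$ to $O(a\|\mu\|)$.

In the last term the integrand is $O(a)$. A point $x$ lies within $\rho_{i'}^2$ of the boundary of $Q_{i'}(x)$ with probability $O(\rho_{i'})$, so such points contribute $O(a\|\mu\|)$ in expectation. For the other $x$ apply (2.5). The resulting triples satisfy
$$\rho_{i'}^2\le|x-y|\lesssim\rho_i,\qquad\tau(z)\le C\lambda_{i'-2}/|x-y|\le|x-y|^K.$$
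Each pair occurs for $O(1)$ values of $i$, and (4.1) follows.

**Choosing the lighter point.** Consider an admissible triple of generation $i$ that is not counted in $V_0$, and write $P=P_{\lambda_{i+2}}$. The open balls of radius $|x-y|/2$ about $x$ and $y$ are disjoint and lie in $B_{xy}$. By symmetry, at the cost of a factor $2$, we may assume that the one about $x$ carries at most half of $P(B_{xy},z)$.

Choose powers of two $r,u$ with $r/2<|x-y|\le r$ and $u/2<P(B_{xy},z)\le u$. Then $\lambda_{i+1}<r<2\lambda_i$ and $u\lesssim a$. The point $z$ lies in the set $S=S(x,i,u,r)\subset S_x$ defined by $\lambda_{i+L}<\tau(z)\le\lambda_{i-2}$ and
$$P(B(x,r),z)\le u,\qquad P\big(B(x,5r)\setminus B(x,r/4),z\big)\ge u/4.\tag{4.2}$$
Thus
$$V\le V_0+2\int\sum_{i,u,r}\int_SF_{x,r}\,d\theta\,d\mu(x).\tag{4.3}$$

Cover $S$ by the cells $I$ of diameter $\approx\lambda_{i+2}/r$ that meet it. On these cells $\tau\le2\lambda_{i-2}$, and (4.2) holds up to constants by (2.3). By (2.4) the mean of $F_{x,r}$ over $I$ is $O(u)$.

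*For fixed $x,i,u$, the cells belonging to the different $r$ have bounded overlap.* Indeed, at a point $z$ the largest $r$ gives $P(B(x,r),z)\lesssim u$. Each $r'\le r/8$ that occurs at $z$ contributes $\gtrsim u$ to this quantity, from shells of bounded overlap.

Discard $I$ if $B(x,2\lambda_i)\not\subset Q_i(x)$, or if $I$ comes within $\lambda_i$ of the boundary of a first-grid cube of size $\lambda_{i-2}$. This has probability $O(\lambda_i^{1/12})$. So the discarded cells contribute $O(a\|\mu\|)$ to (4.3) in expectation. On each remaining cell, with $Q=Q_i(x)$, the function $w=w_Q$ is constant and $\chi_i=1$. Let $T$ be large.

**Cells with $w>Tu$.** On these cells $\mathcal E_{i+2}F_{B(x,\lambda_{i+1})}\le Cu\le w/4$. Sum in $r$ and in $u<w/T$. The contribution to (4.3) is then
$$\lesssim T^{-1}\sum_i\int_{\mathcal G_i}\chi_i\,w\,d\mathfrak m,$$
where $\mathcal G_i$ is the set on which $\tau\le2\lambda_{i-2}$ and $\mathcal E_{i+2}F_{B(x,\lambda_{i+1})}\le w/4$. We split $\mathcal G_i$ into three parts.

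* Where $\tau>\lambda_{i+2}$, each $z$ occurs for $O(1)$ values of $i$. The integrals sum to $O(a\|\mu\|)$.
* Where $g_Q<w/2$, the integral over $x\in Q$ is at most
$$\int\chi_i\,wg_Q1_{\{g_Q<w/2\}}\le2\int\chi_i\Delta(g_Q,w)\le2\int\chi_i\Delta(h_Q,w),$$
by Jensen's inequality. These integrals sum to at most $2W$.
* Elsewhere $\tau\le\lambda_{i+2}$ and $w\le4\mathcal E_{i+2}F_{Q\setminus B(x,\lambda_{i+1})}$. Apply (2.5). The resulting triples have generation between $i-O(1)$ and $i$, and they are admissible by (2.6). These integrals sum to $O(V)$.

**Cells with $w\le Tu$.** Subdivide $I$ dyadically. Stop at a cell as soon as the mean of $F_{x,r}$ on it exceeds $T^2u$, or its diameter is at most $\lambda_{i+L}/2$. On every final cell the mean is $O(T^2u)$. The final cells of the second kind that meet $S$ lie in $\{\lambda_{i+L}/2<\tau\le2\lambda_{i-2}\}$. They therefore contribute $O(T^2a\|\mu\|)$.

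Now let $z$ lie in a cell of the first kind, of diameter $\alpha$. Then $\lambda_{i+L+2}\lesssim\alpha r\lesssim\lambda_{i+2}$. By (2.4) and (2.1), the mean of $F_Q$ over $B(z,4\alpha r)$ is $\gtrsim T^2u$. So is the mean of $h_Q$ over $B(z,C\alpha r)$, and this ball lies in the first-grid cube $R$ of size $\lambda_{i-2}$ containing $I$. Hence the cube of size $\lambda_{i+L+2}$ containing $z$ is a subset of
$$\mathcal H=R\cap\{M_{HL}(h_Q1_R)>2v\},\qquad v=cT^2u.$$
For fixed $i,u,Q,R$, the set of such $(x,z)$ thus has $\mathfrak m$-measure at most
$$\int_{\mathcal H}h_Q\le\int_{R\cap\{h_Q>v\}}h_Q+v|\mathcal H|\lesssim\int_{R\cap\{h_Q>v\}}h_Q.$$
For large $T$ we have $v\ge2w$. Multiply by $T^2u$ and sum over $u\lesssim a$. The cells of the first kind contribute
$$\lesssim T^2\sum_{i,Q}\int\chi_i\,h_Q\min(h_Q,a_1)1_{\{h_Q>2w_Q\}}\lesssim T^2W.$$
Here we used that $\Delta(h,w)\gtrsim h\min(h,a_1)$ when $h>2w$ and $w\le a_1/4$.

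Altogether $V\le V_0+CT^{-1}V+CT^2(a\|\mu\|+\mathbb EW)$. Choosing $T$ large and using (4.1) proves (2.7). ∎

## 5. Proof of (2.8)

The hypothesis $d\ge4$ is needed in this section. We may assume that $V_0>0$, so that $\|\mu\|\lesssim a$ by (2.2). Let $N_0$ be a large absolute constant, let $\gamma>0$ be small in terms of $N_0$, and put $K=2/\gamma$. For $k\ge0$ set
$$\tau_k=\lambda_0^{K(1+\gamma)^k},\qquad\delta=\delta_k=\tau_k^{1+3\gamma},\qquad\varrho=\varrho_k=\tau_k^{4\gamma}.$$
The triples with $z\in G$ contribute $\int_GF^2\le a\|\mu\|$ to $V_0$. Every other triple counted in $V_0$ satisfies, for some $k$,
$$\tau_{k+1}<\tau(z)\le\tau_k,\qquad|x-y|\ge\tau_k^\gamma.\tag{5.1}$$

**Removing heavy clusters.** Fix $x$ and $k$, and let
$$S=\{z\in S_x:\tau(z)\le\tau_k,\ P_\delta(B(x,\varrho),z)\ge C_2a\}.$$
For dyadic $r\ge\tau_k^\gamma$, cover $S$ by cells of diameter $\approx\tau_k/r$. Let $z$ lie in such a cell, and let $z^*$ be a point of $S$ nearest to $z$. By (2.4) and (2.3), the mean of $F_{x,r}$ over the cell is $\lesssim P_{\tau_k}(H_{x,r},z^*)$. Since $z^*$ does not depend on $r$, (2.2) gives
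$$\sum_r\int_SF_{x,r}\,d\theta\lesssim a\,\theta\{z\in S_x:\operatorname{dist}(z,S)\le C\tau_k^{1-\gamma}\}.$$
As $\varrho\tau_k^{1-\gamma}=\delta$, (2.3) shows that $P_\delta(B(x,\varrho),z)\gtrsim C_2a$ on the last set. If $C_2$ is large, then (2.2) forces $\delta<\tau(z)\lesssim\tau_k^{1-\gamma}$ there. These ranges have bounded overlap in $k$. So the triples (5.1) with $z\in S$ contribute $O(a\|\mu\|)$, and the same holds with $y$ in place of $x$.

**From pairs to triples.** Let $\Omega_k=\{\tau_{k+1}/2<\tau\le2\tau_k\}$. Let $\nu_z$ be the restriction of $\delta^{-1}\mu$ to
$$\{x:|\varphi(x,z)|\le\delta,\ P_\delta(B(x,\varrho),z)\le C_3a\}.$$
Consider a pair as in (5.1) and a half-plane bounded by the line $xy$. In it, the region $|\varphi(x,\cdot)|,|\varphi(y,\cdot)|\le\delta$ has area $\approx\delta^2/|x-y|$ and diameter $\lesssim\delta/|x-y|\le\tau_k^{1+2\gamma}$. So by (2.3), for a suitable $C_3$, the remaining triples (5.1) have $\Pi$-measure $\lesssim\int_{\Omega_k}\|\nu_z\|^2\,dz$.

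By (2.1), $\sum_k\int_{\Omega_k}\|\nu_z\|\,dz\lesssim\|\mu\|$. Also $\nu_z(B(x,\varrho))\le2C_3a$ for $\nu_z$-almost every $x$. So if $\|\nu_z\|>Ta$ with $T$ large, at least half of $\nu_z\times\nu_z\times\nu_z$ is carried by $\varrho$-separated triples. It follows that
$$V_0\lesssim Ta\|\mu\|+\frac{\mathcal T}{Ta},\qquad\mathcal T=\sum_k\delta_k^{-3}\iiint|Z_k|\,d\mu(x)\,d\mu(y)\,d\mu(v).$$
Here $Z_k$ is the set of $z\in\Omega_k$ with $|\varphi(\cdot,z)|\le\delta_k$ at each of $x,y,v$. The integral is over $\varrho_k\le r\le\min(|v-x|,|v-y|)$, where $r=|x-y|$. It suffices to prove that
$$\mathcal T\lesssim aV+a^2\|\mu\|.\tag{5.2}$$

Let $\beta$ be the distance from $v$ to the line $xy$, and let $\mathbf n$ be the unit normal from that line towards $v$. For $z\in\Sigma_{xy}$,
$$\varphi(v,z)=(v-x)\cdot(v-y)-2\beta\,(z-x)\cdot\mathbf n,\qquad|(v-x)\cdot(v-y)|+\beta\ge|v-x||v-y|.\tag{5.3}$$
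The inequality follows from Lagrange's identity. If $Z_k\ne\emptyset$, then some $z\in\Sigma_{xy}$ has $|\varphi(v,z)|\lesssim\delta/r\ll r^2$. Hence $\beta\gtrsim r^2$.

Let $c$ and $R$ be the circumcenter and circumradius of the triangle $xyv$. Write $z=c+p+q$, with $p$ parallel and $q$ perpendicular to its plane. On $Z_k$ we have $|p\cdot(x-y)|\le\delta$ and $|p\cdot(x-v)|\le\delta$. So $p$ lies in a parallelogram of area $4\delta^2/(r\beta)$ and diameter $O(\delta/r^3)$. For fixed $p$, the number $|q|^2$ lies in an interval of length $2\delta$, and
$$|q|^2=1-R^2+O(\delta/r^3),\qquad dq=\tfrac12|q|^{d-4}\,d(|q|^2)\,d\zeta,\quad\zeta=q/|q|.\tag{5.4}$$
Put $\psi_k=r^{N_0}\tau_k^{\gamma/2}$. For small $\gamma$ we have $\tau_k+\delta/r^3\ll\psi_k^2$. We call a term of $\mathcal T$ *transversal* if $1-R^2>\psi_k^2$, and *tangential* otherwise.

**The transversal terms.** Let $\psi=(1-R^2)^{1/2}$. The points $z(\zeta)=c+\psi\zeta$ lie on all three unit spheres. The part of $Z_k$ with direction $\zeta$ is within $C\delta/(r^3\psi_k)\le\tau_k^{1/2}$ of $z(\zeta)$. So if that part is nonempty, then $z(\zeta)$ belongs to
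$$\Sigma'=\{z\in\Sigma_{xy}:\tau(z)\le r^{10}\}.$$

For fixed $x,y,v,\zeta$, only $O(1)$ values of $k$ contribute. Indeed, there are $O(1)$ values with $\varrho_k\le r<\tau_k^{\gamma^2}$. If $r\ge\tau_k^{\gamma^2}$, the distance above is $O(\tau_k^{1+2\gamma})$, so $\tau_{k+1}/4<\tau(z(\zeta))\le3\tau_k$. By (5.4), the transversal terms therefore satisfy
$$\sum_k\delta_k^{-3}|Z_k|\lesssim\frac{\psi^{d-4}}{r\beta}\operatorname{meas}\{\zeta:z(\zeta)\in\Sigma'\}.\tag{5.5}$$

Parametrize $\Sigma_{xy}$ by $\zeta$ and the polar angle $\vartheta$ from $\pm\mathbf n$. Choose the sign so that the points $z(\zeta)$ have angle $\vartheta_0\le\pi/2$. Then
$$|\varphi(v,z)|\approx\beta|\cos\vartheta-\cos\vartheta_0|,\qquad d\sigma_{xy}\approx r^{-1}(\sin\vartheta)^{d-4}\,|d\cos\vartheta|\,d\zeta.$$
Define $h$ by $\cos\vartheta_0-\cos(\vartheta_0+h)=r^{10}/\beta$. Then $h(\vartheta_0+h)\approx r^{10}/\beta$ and $h\lesssim r^4$. Let $\mathcal U(v)$ be the set of $(\vartheta,\zeta)$ with $\vartheta_0\le\vartheta\le\vartheta_0+h$ and $z(\zeta)\in\Sigma'$. Since $d\ge4$, the right side of (5.5) is $\lesssim r^{-10}\sigma_{xy}(\mathcal U(v))$.

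For $z\in\Sigma_{xy}$ let $z^*$ be a nearest point of $\Sigma'$; it does not depend on $v$. If $z\in\mathcal U(v)$, then $z^*$ is at angular distance at most $h$ from $z$. Hence $|\varphi(v,z^*)|\lesssim r^{10}$. Also $\tau(z)\le r^3$, so $(x,y,z)$ is admissible by (2.6). Applying (2.2) at $z^*$ gives
$$\mu\{v:z\in\mathcal U(v)\}\lesssim ar^{10}.$$
Integrating, we find that the transversal terms contribute $O(aV)$.

**The tangential terms.** By (5.4), $\delta^{-3}|Z_k|\lesssim r^{-3}\psi_k^{d-4}$. If $d\ge5$, this is at most $\tau_k^{\gamma/2}$. The total is then $O(\|\mu\|^3)=O(a^2\|\mu\|)$, and (5.2) is proved.

Let $d=4$. Fix $k$, $x$ and the dyadic size of $r$, and put $\psi=C\psi_k$. Write $y\sim v$ if $x,y,v$ have mutual distances $\gtrsim r$ and there is a *witness* $z$ with
$$\tau(z)\le\psi^2,\qquad|z-c|\le\psi,\qquad|\varphi(\cdot,z)|\le\psi^2\text{ at }x,y,v.$$
This relation is symmetric, and it holds for every nonzero tangential term. Let $\lessapprox$ denote inequality up to a factor $Cr^{-C}$, with $C$ independent of $N_0$. We claim that
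$$(\mu\times\mu)\{y\sim v\}\lessapprox\psi^{1/10}a^2.\tag{5.6}$$
For large $N_0$ this bound, multiplied by $r^{-3}$, sums over $r$ and $k$ to $O(a^2)$. So (5.6) implies (5.2).

First let $y\sim v$ with witness $z$, and let $\eta\ge\psi$. Then
$$|z_0-z|\le\eta\ \text{ and }\ |\varphi(x,z_0)|,|\varphi(y,z_0)|\le\psi^2\quad\Longrightarrow\quad|\varphi(v,z_0)|\lessapprox\eta^2.\tag{5.7}$$
Indeed, $\varphi(u,z_0)-\varphi(u,z)=-2(u-c)\cdot(z_0-z)+O(\eta^2)$ for all $u$, and $v-c$ is a linear combination of $x-c$ and $y-c$ with coefficients $O(1/r)$. Take $z_0$ to be another witness and use (2.2). We see that for fixed $y$, the $v\sim y$ having a witness in a given ball of radius $\psi$ have measure $\lessapprox a\psi^2$.

Next let $D=|y-y'|\ge\psi$. Suppose that $y\sim v$ with witness $z$, and that $y'\sim v$. Both triangles have area $\gtrsim r^3$ by (5.3). So their circumcenters, and hence their witnesses, are $\lessapprox D$ apart. Applying (5.7) to the triangle $x,v,y'$ with $z_0=z$ gives $|\varphi(y',z)|\lessapprox D^2$.

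The point $z$ is within $O(\psi^2/r)$ of the two-sphere $\Sigma_{xy}$. By (5.3), $\varphi(y',\cdot)$ is an affine function of one coordinate on this sphere, with coefficients of total size $\gtrsim rD$. So $z$ is within $\psi$ of a zone of area $\lessapprox D$ that depends only on $x,y,y'$. Covering this neighborhood by $\lessapprox D\psi^{-2}$ balls of radius $\psi$ gives
$$\mu\{v:v\sim y,\ v\sim y'\}\lessapprox aD.$$

Finally, $\mu(B(y,\psi))\lesssim a\psi$ whenever $y$ has a witness. Partition $\operatorname{supp}\mu$ by $O(\eta^{-4})$ cubes $B$ of side $\eta=\psi^{1/5}$. The Cauchy–Schwarz inequality in $v$, applied on each cube, gives
$$(\mu\times\mu)\{y\sim v\}\lessapprox\sum_B\big(a^2\eta\,\mu(B)^2+a^3\psi\,\mu(B)\big)^{1/2}\lesssim a^2(\eta^{1/2}+\psi^{1/2}\eta^{-2}).$$
This is (5.6), and (2.8) is proved. ∎

## 6. Proof of the lower bound

Now $d\ge2$ and $n=d-1$. The notation of this section is independent of §§2–5. We prove the following statement.

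*Let $E_1,E_2,\dots$ be finitely many sets of $N$ radii, each lying to the right of the preceding one. Let $t_j^-$ and $t_j^+$ be the extreme points of $E_j$, and suppose that $\epsilon_j=t_j^-/t_j^+\le1/2$. Then*
$$\|\mathcal M_{\cup E_j}\|\gtrsim N\min\Big(1,\sum_j\epsilon_j^{4n}\Big).\tag{6.1}$$

This suffices. Testing on a small ball shows that an interval $[t,2t]$ contains $O(\|\mathcal M_E\|)$ points of $E$. Take $N=\lceil C\|\mathcal M_E\|\rceil$ with $C$ large. Apply (6.1) to blocks of $N+1$ consecutive radii, in each of the $N+1$ possible positions. This gives $\sum_k(t_k/t_{k+N})^{4n}\le N+1$. By the arithmetic–geometric mean inequality, $\sum_kt_k/t_{k+4nN}\le N+1$. Hence $\Lambda(E)\lesssim N$.

**Random Venetian blinds.** Write points as $(x,y)\in\mathbb R^n\times\mathbb R$. For $b\in\mathsf B=[0,1]^n$ put $\pi_b(x,y)=y-b\cdot x$. A *sweep* is specified by

* a unit vector $e\in\mathbb R^n$ and an integer $L\ge2$;
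* slopes $\beta_m=\beta_0+ms=O(1)$, $1\le m\le M$, where $0<s\le1$;
* a length $\ell>0$ and a linear density $\rho>0$.

Write $x=\xi e+x''$ with $x''\perp e$, and put $\ell_m=\ell L^{-m}$ and $\sigma=s\ell_M$. On $[0,\ell)$ let $h_1(\xi)=\beta_1\xi$ and
$$h_{m+1}(\xi)=h_m(\xi)+s(\xi-j\ell_m)+U_{m,j},\qquad j\ell_m\le\xi<(j+1)\ell_m,$$
where the $U_{m,j}$ are independent and uniform on $[0,s\ell_m]$. Let $\nu$ be the uniform probability density on
$$\{0\le\xi<\ell,\ |x''|\le\sigma,\ 0\le y-h_M(\xi)\le\sigma\}.$$
An *$m$-plate* is a translate of
$$\mathsf P_m=\{|\xi|\le C\ell_{m-1},\ |x''|\le C\sigma,\ |y-\beta_m\xi|\le Cs\ell_m\}.$$
Since $0\le h_M-h_m\le4s\ell_m$, the $2\sigma$-neighborhood of $\operatorname{supp}\nu$ is covered by $L^{m-1}$ such plates.

To *apply* the sweep to $f\ge0$, take a Poisson process of intensity $f/(\rho\ell)$. At each of its points place an independent copy of $\rho\ell\,\nu$, and add these copies.

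We start from a multiple $f_0$ of the indicator of a ball of radius $\sigma_0$, with $\int f_0=m_0$, and apply finitely many sweeps in succession. Each $\ell$ is taken so small that $\operatorname{supp}\nu\subset B(0,\sigma'/2)$, where $\sigma'$ is the preceding value of $\sigma$. The resulting random function $f$ has $\mathbb E\int f=m_0$. For each sweep and each $m$,
$$\operatorname{supp}f\text{ is covered by }m\text{-plates whose expected number is }m_0/(\rho\ell_{m-1}).\tag{6.2}$$
Moreover, $\Gamma(w)=m_0^{-1}\mathbb E\int f(z)f(z+w)\,dz$ satisfies
$$\Gamma\lesssim\|f_0\|_\infty1_{B(0,4\sigma_0)}+\sum_{\rm sweeps}\sum_mK_m,\qquad K_m=\frac{\rho}{\sigma^{n-1}s\ell_m}\min\Big(1,\frac{|\xi|+\ell_M}{\ell_m}\Big)1_{\mathsf P_m}.\tag{6.3}$$

To see (6.3), note that a sweep convolves $\Gamma$ with a probability measure on $B(0,\sigma')$. It then adds $\rho\ell$ times the expected density of the difference of two independent points of $\nu$. For $m<M$, consider the event that the two $\xi$-coordinates lie in the same grid interval of length $\ell_{m-1}$ but in different ones of length $\ell_m$. On this event their difference has density $\lesssim\ell^{-1}\min(1,|\xi|/\ell_m)$. Given the $\xi$-coordinates, the difference in $y-\beta_m\xi$ is $O(s\ell_m)$, and it has density at most $1/(s\ell_m)$ because of $U_{m,j}$. Pairs in the same interval of length $\ell_{M-1}$ give $K_M$. The later convolutions move points by at most $2\sigma$ in total, which only changes the constants.

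Let $b\in\mathsf B$ and $\gamma_m=|b\cdot e-\beta_m|$. Suppose that $|g(x)-b\cdot x|\le s|x|/4$ for $|x|\lesssim\ell$. If $\gamma_m\ge s/2$, the graph of $g$ meets $\mathsf P_m$ only where $|\xi|\lesssim s\ell_m/\gamma_m$. Then $\int K_m(x,g(x))\,dx\lesssim\rho(s\gamma_m^{-2}+L^{m-M}\gamma_m^{-1})$. Hence, for $\gamma\ge s/2$ and for every $m$ respectively,
$$\sum_{m:\,\gamma_m\ge\gamma}\int K_m(x,g(x))\,dx\lesssim\frac\rho\gamma,\qquad\int K_m(x,g(x))\,dx\lesssim\frac{\rho L}s.\tag{6.4}$$

**Lemma.** *Let $Z\subset\mathsf B$ be compact with $|Z|\le1/2$, let $0<p\le p_0(n)$, and let $\eta>0$. There is a finite family of closed slabs meeting $\mathsf B$, of width at most $1$, with the following property. If $X$ is their counting function on $\mathsf B$ and $Y=\{X=1\}\setminus Z$, then*
$$|Y|\gtrsim p,\qquad|\{X\ge2\}|\lesssim p|Y|,\qquad|\{X\ge1\}\cap Z|\le\eta.$$

*Proof.* Choose finitely many disjoint closed cubes $I\subset\mathsf B\setminus Z$ of total measure at least $1/4$. If $n=1$, these are the slabs.

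Otherwise write $I=I'\times I_n$, and use the construction above with $n-1$ in place of $n$. Let $m_0=1$. Let the initial ball have radius $c|I_n|$ and center $(0,y_0)$, where $y_0$ is the midpoint of $I_n$. Then $\pi_{b'}(\operatorname{supp}f)$ lies in the middle half of $I_n$ for all $b'\in[0,1]^{n-1}$.

For each coordinate vector $e$, remove the corresponding side of $I'$ from $[-1,2]$. For each of the two remaining intervals apply a sweep with $L=2$ and $\rho=\sqrt s$, whose slopes lie in that interval and are $s$-dense in it.

Let $\varpi$ be the last value of $\sigma$. Take a Poisson process of intensity $p|I_n|f/\varpi$, and attach to each of its points $(x,y)$ the slab $\{|b_n-\pi_{b'}(x,y)|\le\varpi/2\}$.

If $b'\notin I'$, some sweep has a slope with $|b'\cdot e-\beta_m|\le s$. Its $m$-plates project under $\pi_{b'}$ to intervals of length $O(s\ell_{m-1})$. By (6.2), the section of $\{X\ge1\}$ over $b'$ has expected length $O(\sqrt s)$.

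If $b'\in I'$ is at distance at least $\sqrt s$ from $\partial I'$, then (6.3) and (6.4) bound the projected density:
$$\mathbb E\|\pi_{b'}f\|_2^2=\int\Gamma(x,b'\cdot x)\,dx\lesssim|I_n|^{-1}.$$
Therefore $\mathbb E\int X\,db_n=p|I_n|$ and $\mathbb E\int X(X-1)\,db_n\lesssim p^2|I_n|$.

Take the union of these families over all $I$, and use $1_{\{X=1\}}\ge X-X(X-1)$. For small $s$ we obtain
$$\mathbb E|Y|\ge p/8,\qquad\mathbb E|\{X\ge2\}|\le Cp^2,\qquad\mathbb E|\{X\ge1\}\cap Z|\le\eta p/32.$$
So some realization satisfies $|Y|\ge p/16+(32Cp)^{-1}|\{X\ge2\}|+\eta^{-1}|\{X\ge1\}\cap Z|$. As $|Y|\le1$, this proves the Lemma. ∎

**The test function.** Identify $b\in\mathsf B$ with $\omega=(\omega',\omega_d)=(-b,1)/\sqrt{1+|b|^2}$. Under this identification $\theta$ is comparable to Lebesgue measure. For $\tilde\omega$ near $\omega$, the vectors $t(\tilde\omega-\omega)$ lie on a graph
$$y=g(x)=b\cdot x+O(|x|^2/t).\tag{6.5}$$
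Let $f_0=1_{B(0,\sigma_0)}$, with $\sigma_0$ so small that the annuli $\{||z|-t|\le2\sigma_0\}$, $t\in\bigcup E_j$, are disjoint. We choose the sweeps in stages, starting from $Z_0=\emptyset$.

At stage $j$, stop if $|Z_{j-1}|>1/2$. Otherwise apply the Lemma to $Z_{j-1}$, with $p=p_0\epsilon_j^{2n}$ and $\eta\le2^{-j}\min_{i<j}|V_i|$. Here the $V_i$ are the sets of directions chosen at earlier stages, as described below. For each slab $\{b\cdot e\in\mathsf I\}$ we make one sweep, with
$$L=\lceil\epsilon_j^{-n}\rceil,\qquad\rho=s\,(t_j^-)^n.$$
Its slopes fill $\mathsf I$ except for a margin $\kappa$ at each end. We first take $\kappa$ so small that the margins contain at most half of $Y$. We then take $s\ll\kappa$ so small that $\sum\rho/\kappa\le(t_1^-)^n$, the sum being over the sweeps of all stages. Finally we take $\ell\ll st_1^-/L$.

For each $m$ consider a periodic array of closed boxes in the variable $\omega'$. Their sides are $\ell_{m-1}/t_j^+$ along $e$ and $\sigma/t_j^+$ in the perpendicular directions. The periods are $1/\epsilon_j$ times the sides. Call such a box a *cap* if it is contained in
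$$Y\cap\{|b\cdot e-\beta_m|\le s/(2L)\}.$$
Let $V_j$ be the union of the caps of stage $j$, and put $Z_j=Z_{j-1}\cup V_j\cup\{X\ge2\}$.

The set $Y$ is open up to a null set. So if $s$ and then $\ell$ are small enough, $|V_j|\approx\epsilon_j^nL^{-1}|Y|\approx\epsilon_j^{2n}|Y|$. Hence $|V_j|\gtrsim\epsilon_j^{4n}$ and $|Z_j\setminus Z_{j-1}|\lesssim|V_j|$. Whether or not the process stops early,
$$\sum_j|V_j|\gtrsim\min\Big(1,\sum_j\epsilon_j^{4n}\Big).\tag{6.6}$$

**Estimation of the level sets.** Let $V_j'$ be $V_j$ with the slabs of all later stages removed, so that $|V_j'|\ge|V_j|/2$. For $t\in E_j$ put
$$u(z)=\int_{V_j'}f(z+t\omega)\,d\theta(\omega)\le\mathcal A_tf(z).$$
Clearly $\mathbb E\int u\approx m_0|V_j|$. We claim that
$$\mathbb E|\{u>0\}|\lesssim m_0|V_j|,\qquad\mathbb E\int u^2\lesssim m_0|V_j|.\tag{6.7}$$

By (6.5), the $t$-dilate of a cap with index $m$ lies in a translate of $C\mathsf P_m$. By (6.2), this cap contributes to the first quantity at most a constant times
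$$\frac{m_0}{\rho\ell_{m-1}}\cdot\ell_{m-1}\sigma^{n-1}s\ell_m\le m_0\,\ell_{m-1}\sigma^{n-1}(t_j^+)^{-n}.$$
This is comparable to $m_0$ times the measure of the cap, which gives the first bound.

For the second bound it suffices to show that $\int_{V_j}\Gamma(t(\tilde\omega-\omega))\,d\theta(\tilde\omega)\lesssim1$ for $\omega\in V_j'$. The first term of (6.3) is at most $1$. Each $K_m$ contributes $\lesssim t^{-n}\int K_m(x,g(x))\,dx$, and we use (6.4).

* The sweeps whose slabs do not contain $\omega$ contribute $\lesssim t^{-n}\sum\rho/\kappa\le1$. These include all later sweeps and all but one sweep of stage $j$.
* At each stage $i<j$ at most one slab contains $\omega$, since $\omega\notin Z_{j-1}$. Its sweep contributes $\lesssim(t_i^+/t)^n$. These terms sum to $O(1)$.
* In the sweep to which the cap of $\omega$ belongs, the indices other than that of the cap contribute $\lesssim t^{-n}\rho/s\le1$.
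* For the index $m$ of the cap, the $\tilde\omega\in V_j$ with $t(\tilde\omega-\omega)\in\mathsf P_m$ lie in $O(1)$ caps of the same array, because $t\ge t_j^-$. They contribute $\lesssim\|K_m\|_\infty\,\ell_{m-1}\sigma^{n-1}(t_j^+)^{-n}\le L\epsilon_j^n\lesssim1$.

This proves (6.7). For a small constant $c$, its first part gives $\mathbb E\int_{u>c}u\gtrsim m_0|V_j|$. Its second part and the Cauchy–Schwarz inequality then give $\mathbb E|\{\mathcal A_tf>c\}|\gtrsim m_0|V_j|$. These level sets lie in disjoint annuli, so
$$\mathbb E\big|\{\mathcal M_{\cup E_j}f>c\}\big|\gtrsim N\sum_j|V_j|\;\mathbb E\|f\|_1.$$
Together with (6.6), this proves (6.1) and completes the proof of the Theorem. ∎
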